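\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\cW{\mathcal{W}}
\def\bm{\mathbf{m}}
\def\bd{\mathbf{d}}
\def\conv{\mathrm{conv}}
\def\proj{\mathrm{proj}}
\def\op{\mathrm{op}}
\def\la{\langle}
\def\ra{\rangle}

\title{Commutative association schemes and Euclidean buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every infinite, finitely generated, commutative association scheme with finite valencies comes from a Euclidean building. Modulo finite blocks, its points are the lattice points of a locally compact Euclidean building, and its relations are the orbits of a finite group on vector distances. No group action and no curvature condition is assumed: the building is constructed from the commutativity of the intersection numbers. This is an analogue in all ranks of Ivanov's classification of infinite distance regular graphs. We give applications to Bose--Mesner algebras and to totally disconnected Gelfand pairs.
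\end{abstract}

\section*{Introduction}

An \textit{association scheme} is a set whose ordered pairs are partitioned into relations, in such a way that the number of points common to two spheres depends only on their radii and on the relation between their centres. The adjacency operators of the relations span the \textit{Bose--Mesner algebra}, and the scheme is \textit{commutative} if this algebra is commutative. Distance regular graphs give commutative schemes, and so do Gelfand pairs $(G,K)$ with $K$ compact and open. In this paper we describe the infinite commutative schemes. All valencies are finite, as in~\cite{Voi}, and we assume that finitely many relations form a connected graph.

For distance regular graphs the answer is classical. By a theorem of Ivanov~\cite{Iva}, proved earlier by Macpherson~\cite{Mac} in the distance transitive case, an infinite distance regular graph of finite valency is the distance two graph on one class of vertices of a biregular tree. Examples of higher rank are carried by the special vertices of regular affine buildings~\cite{Car,Par}. Abramenko, Parkinson and Van Maldeghem~\cite{APV17} attach a scheme to the simplices of each spherical cotype in a regular building of any type. Using~\cite{APV13}, they show that for irreducible infinite types this scheme is commutative only for special vertices of affine buildings. One may ask whether this scarcity is a feature of buildings or of commutativity itself. We show that it is the latter.

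Let $V$ be a Euclidean vector space, let $W\leq \mathrm{O}(V)$ be a finite group preserving a lattice $\Lambda$, and let $W_0$ be the subgroup generated by the reflections in $W$. Let $\Delta$ be a Euclidean building modelled on $(V,W_0)$, with a family of charts for its apartments whose transition maps lie in $W_0\ltimes\Lambda$. We do not require $\Delta$ to be thick or irreducible, so trees, Euclidean spaces and products are allowed. Write $\Delta_\Lambda$ for the set of points with coordinates in $\Lambda$, and $\bd(p,q)\in V/W_0$ for the vector distance.

\begin{mainthm}
Let $X$ be an infinite, finitely generated, commutative association scheme with finite valencies, and write $r(x,y)$ for the relation containing $(x,y)$. There are $V,W,\Lambda,\Delta$ as above, with $\Delta$ locally compact, and a surjection $\iota:X\to\Delta_\Lambda$ with the following properties.
\begin{enumerate}
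\item[\rm(a)] The map $\iota$ is a quasi-isometry from $X$ to $\Delta$.
\item[\rm(b)] There is a finite closed set $E$ of relations such that $\iota x=\iota y$ if and only if $r(x,y)\in E$.
\item[\rm(c)] We have $r(x,y)E=r(x',y')E$ if and only if $\bd(\iota x,\iota y)$ and $\bd(\iota x',\iota y')$ lie in the same $W$-orbit.
\end{enumerate}
\end{mainthm}

Thus the quotient of $X$ by $E$ is exactly the scheme of lattice points of $\Delta$. Every locally finite regular affine building occurs, by~\cite{Par}. This includes the exotic buildings of dimension two, so the conclusion cannot be reached by first producing a group. The finite blocks cannot be avoided, since one may take a direct product with any finite commutative scheme, and we do not attempt to describe them.

The proof has the following steps.
\begin{enumerate}
\item[(1)] In Section~\ref{sec:gauge} we construct a vector valued distance on $X$ of maximal rank, and its Busemann functions. Maximality forces every pair of points into a quasi-flat.
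\item[(2)] In Sections~\ref{sec:weyl} and~\ref{sec:infinity} we obtain $W$ by differentiating one Busemann function along the flats of another, and show that the Busemann functions are the chambers of finitely many spherical buildings.
\item[(3)] In Section~\ref{sec:trees} a counting argument shows that each panel at infinity satisfies the four point condition of a tree, with no error term.
\item[(4)] In Section~\ref{sec:building} we assemble $\Delta$ from these trees.
\end{enumerate}

The closest earlier results in higher rank assume both a group and a geometry. Caprace and Ciobotaru~\cite{CC} characterise Gelfand pairs among groups acting on Euclidean buildings. Monod~\cite{Mon20} proves that every Gelfand pair has an Iwasawa decomposition. With the help of~\cite{CM} he then identifies the geodesically complete, locally compact CAT(0) spaces on which such a group can act cocompactly. Zhang~\cite{Zha} studies commutative Hecke algebras inside reductive $p$-adic groups. General totally disconnected groups are singled out in~\cite{Mon26} as the main difficulty in understanding Gelfand pairs. The compactly generated ones, with $K$ open, are covered by the special case of our theorem in which the scheme has a sufficiently transitive group (Corollary~\ref{cor:gelfand}).

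Several ideas in the proof have earlier sources. The monotonicity in Section~\ref{sec:gauge} and the extremal argument in Theorem~\ref{thm:tree} are modelled on Ivanov's diameter bound (see \cite[\S5.9]{BCN}). The invertibility of derivatives in Section~\ref{sec:weyl} is in the spirit of the Lipschitz light maps of Cheeger and Kleiner~\cite{CK}. The description of a Euclidean building by its panel trees is due to Tits~\cite{Tit}, and our construction of points as valuations follows the rank two work of Struyve and Van Maldeghem~\cite{SV}. The opposition relation in Section~\ref{sec:building} is used much like a $1$-twinning~\cite{AV}.

\section{Background and definitions}

\subsection{Association schemes}

An \textit{association scheme} is a set $X$ with a surjection $r:X\times X\to I$ such that the diagonal is a fibre $r^{-1}(e)$, we have $r(y,x)=r(x,y)^*$ for an involution $*$ of $I$, and
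$$
p_{ij}^k=|\{z\in X\mid r(x,z)=i,\ r(z,y)=j\}|
$$
is finite and depends only on $i$, $j$ and $k=r(x,y)$. In particular the spheres $xi=\{y\mid r(x,y)=i\}$ are finite. The scheme is \textit{commutative} if $p_{ij}^k=p_{ji}^k$. In that case the relations along a sequence $x_0,\ldots,x_n$ can be permuted arbitrarily by moving its interior points. We call this an \textit{exchange}.

The finite sets $ij=\{k\mid p_{ij}^k>0\}$ define an associative product on subsets of $I$. A nonempty subset $E$ is \textit{closed} if $E=E^*=EE$. In the commutative case the \textit{quotient} by $E$ has points $xE$ and relations $kE$. The scheme is \textit{finitely generated} if $I=\bigcup_n\Sigma^n$ for a finite set $\Sigma=\Sigma^*$ containing $e$. The relations in $\Sigma$ then make $X$ a connected graph, with metric $d$. A \textit{path} means a path in this graph.

From now on $X$ is infinite, finitely generated and commutative, and $o\in X$ is a base point. Constants in $O(\cdot)$ never depend on the points, height functions or flats under consideration.

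\subsection{Buildings}

We treat spherical buildings as sets of chambers with a Weyl distance $\delta$, as in \cite[Chapter~5]{AB}. We use the standard properties of galleries, projections, roots and opposition. For a finite reflection group $W_0$ we write $\ell$ for the length, $w_0$ for the longest element, and $s^*=w_0sw_0$.

Let $W_0$ act on $V$, with open fundamental chamber $C_0$. A \textit{wall} is a translate of a reflecting hyperplane, and a \textit{sector} is an image of $\overline{C_0}$ under $W_0\ltimes V$. We use the following part of the main theorem of~\cite{BSS}, which extends work of Parreau~\cite{Pa}.

\begin{thm}\label{thm:axioms}
Let $\Delta$ be a set with a family of injections $V\to\Delta$, called charts, whose images are called apartments. Then $\Delta$ is a Euclidean building if the following hold.
\begin{enumerate}
\item[\rm(A1)] The family is closed under precomposition with $W_0\ltimes V$.
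\item[\rm(A2)] If two apartments meet, they meet in a finite intersection of closed half-spaces bounded by walls, on which their charts differ by an element of $W_0\ltimes V$.
\item[\rm(A3)] Any two points lie in an apartment.
\item[\rm(GG)] Any two germs of sectors with a common vertex lie in an apartment.
\item[\rm(CO)] Two sectors with a common vertex and opposite germs lie in a unique apartment.
\end{enumerate}
\end{thm}

Here germs are taken at the vertex. If $W_0$ fixes nonzero vectors, then a Euclidean building means the product of $V^{W_0}$ with a building modelled on the orthogonal complement.

\section{Gauges and height functions}\label{sec:gauge}

\subsection{Busemann functions}

Let $\Gamma$ be a totally ordered abelian group. Products of such groups are ordered lexicographically. A \textit{gauge} is a map $\sigma:I\to\Gamma$ such that
$$
\max\sigma(ij)=\sigma(i)+\sigma(j)\qquad\text{for all }i,j\in I.
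$$
Write $\sigma(x,y)=\sigma(r(x,y))$. A sequence $x_0,\ldots,x_n$ is \textit{straight} if $\sigma(x_0,x_n)=\sum\sigma(x_{j-1},x_j)$. The nonempty sets
$$
i\circ j=\{k\in ij\mid\sigma(k)=\sigma(i)+\sigma(j)\}
$$
define a second commutative and associative product on subsets of $I$. Write $i\preceq k$ if $k\in i\circ j$ for some $j$. By commutativity this preorder is directed.

For $r(x,z)=k$ consider the multiset
\begin{equation}\label{eq:S}
S_i(k)=\{\sigma(x,z)-\sigma(x',z)\mid x'\in xi\}=\{\sigma(x,z)-\sigma(x,z')\mid z'\in zi^*\}.
\end{equation}
It depends only on $i$ and $k$, and the two expressions agree by commutativity. For multisets, $S\leq S'$ means that some bijection $S\to S'$ decreases no element. If $(x,z,y)$ is straight then
\begin{equation}\label{eq:mono}
\sigma(x,z)-\sigma(x',z)\leq\sigma(x,y)-\sigma(x',y),
\end{equation}
with equality if and only if $(x',z,y)$ is straight. Hence $S_i(k)$ increases with $k$. We call $\sigma$ \textit{stable} if, for each $i$, the multiset $S_i(k)$ is eventually equal to a constant $S_i$. If $S_i(k)=S_i$ we say that $k$ is \textit{$i$-large}. In this case equality holds in~\eqref{eq:mono} for all $x'\in xi$.

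A \textit{height function} is a map $h$ from $X$ to an abelian group such that, for each $i$, the multiset $\{h(x')-h(x)\mid x'\in xi\}$ is independent of $x$. The family of these multisets is the \textit{type} of $h$. If the group is ordered then their maxima form a gauge $\sigma$, the \textit{gauge of $h$}. We write $x\leq_hy$, and say that $y$ is \textit{above} $x$, if $h(y)-h(x)=\sigma(x,y)$. Then $x\leq_hz\leq_hy$ if and only if $x\leq_hy$ and $(x,z,y)$ is straight. From any point one can ascend or descend by a step with any prescribed relation. If $x\leq_hz$ then
\begin{equation}\label{eq:compare}
\sigma(x,z)-\sigma(x',z)\leq h(x')-h(x),
\end{equation}
with equality if and only if $x'\leq_hz$.

\begin{lemma}\label{lem:busemann}
Let $\sigma:I\to\ZZ^n$ be a stable gauge and let $\sigma'=(\sigma,\tau):I\to\ZZ^n\times\RR$ be a gauge. Then the multisets $S'_i(k)$ of $\sigma'$ converge to limits $S_i'$. For any $x,y\in X$ there is a height function $h$ of type $(S_i')$ and gauge $\sigma'$ with $x\leq_hy$. If $\tau$ takes values in a discrete group, then $\sigma'$ is stable.
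\end{lemma}

\begin{proof}
Let $k_1$ be $i$-large and $i^*$-large for $\sigma$. Suppose that $r(x,z)\succeq k_1$ and $x'\in xi$. Choose $y\in zk_1$ so that $(x,z,y)$ is $\sigma'$-straight. Then $(x',z,y)$ is $\sigma$-straight, and an exchange gives $z'\in x'k_1$ with $r(z',y)=r(x',z)$. As $k_1$ is $i^*$-large, $(x,z',y)$ is $\sigma$-straight. Therefore
$$
\tau(x,z)+\tau(k_1)=\tau(x,y)\leq\tau(x,z')+\tau(x',z),\qquad\text{with }r(x,z')\in ik_1 .
$$
So the first coordinates in $S'_i(k)$ are eventually constant, and the second coordinates are eventually increasing and bounded. This proves the first and last claims.

Take a $\sigma'$-straight ray $y_0,y_1,\ldots$ which begins with the given pair, and in which every relation occurs infinitely often as a step. By exchange, $(r(y_m,y_n))_n$ is cofinal for each $m$. By~\eqref{eq:mono} and the bound just proved, the increasing limit
$$
h(x)=\lim_n\big(\sigma'(y_0,y_n)-\sigma'(x,y_n)\big)
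$$
exists. Its multiset of increments on $xi$ is $\lim_nS_i'(r(x,y_n))\leq S_i'$. Given $\epsilon>0$, for large $m$ and all $n>m$ the triple $(x,y_m,y_n)$ is straight up to an error of at most $(0,\epsilon)$. Exchanging its two steps gives $S'_i(r(x,y_n))\geq S'_i(r(y_m,y_n))-(0,\epsilon)$. Hence $h$ has type $(S'_i)$. Finally $\max S_i'=\sigma'(i)$, since $\sigma'(i)$ bounds every $S_i'(k)$ and belongs to $S'_i(i)$.
\end{proof}

Taking $\sigma=0$, every real gauge $\tau$ has a limit type, which we denote by $S^\tau=(S_i^\tau)$. Taking $\tau=0$, every stable gauge $I\to\ZZ^n$ is the gauge of a height function. Its values therefore lie in a group with at most $|o\Sigma|$ generators.

\subsection{A gauge of maximal rank}

\textit{We fix a stable gauge $\sigma$, with values in some $\ZZ^n$, such that the group $\Lambda$ generated by $\sigma(I)$ has the largest possible rank.} Let $V=\Lambda\otimes\RR$, with the order inherited from $\RR^n$ and with some norm. Let $\Lambda^+$ be the monoid $\sigma(I)$, and let $S=(S_i)$ be the limit type of $\sigma$. Let $\Omega$ be the set of height functions $h:X\to\Lambda$ of type $S$ with $h(o)=0$. It is compact under pointwise convergence.

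By~\eqref{eq:compare}, if $h\in\Omega$, $x\leq_hz$ and $r(x,z)$ is $i$-large, then $x'\leq_hz$ for all $x'\in xi$. We note that
\begin{equation}\label{eq:allvalues}
\{h(y)-h(x)\mid h\in\Omega\}\quad\text{is the underlying set of }S_{r(x,y)}.
\end{equation}
Indeed, for $\mu\in S_{r(x,y)}$ the scheme axioms give $z$ with $r(x,z)$ large and $\sigma(x,z)-\sigma(y,z)=\mu$, and we take $h$ with $x\leq_hz$.

\begin{lemma}\label{lem:linear}
If $(\sigma,\tau)$ is a gauge with $\tau$ real valued, then $\tau$ is a linear function of $\sigma$.
\end{lemma}

\begin{proof}
Let $(h,b)$ be a height function with this gauge and with $b(o)=0$. The values of $b$ generate a group isomorphic to some $\ZZ^m$, so $b=\phi g$, where $\phi$ is a linear form and $(h,g):X\to\Lambda\times\ZZ^m$ is a height function. For a rational form $\phi'$, the gauge $(\sigma,\tau')$ of $(h,\phi'g)$ is stable by Lemma~\ref{lem:busemann}. By maximality $\tau'$ is linear in $\sigma$. Now let $\phi'\to\phi$.
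\end{proof}

Call a finite nonempty subset of $I$ \textit{homogeneous} if $\sigma$ is constant on it.

\begin{lemma}\label{lem:cancel}
If $a,a'$ are homogeneous and $\sigma(a)=\sigma(a')$, then $a\circ c=a'\circ c$ for some homogeneous~$c$.
\end{lemma}

\begin{proof}
Let $G$ be the group of differences of the monoid of homogeneous sets under $\circ$, and let $G_0$ be the kernel of $\sigma:G\to\Lambda$. We must show that $G_0=0$. Union of sets induces a translation invariant join on each coset of $G_0$, so $G_0$ is a lattice ordered group. We claim that it has a strong unit, that is, an element whose multiples are cofinal.

Fix $k_0$ which is $i$-large for all $i\in\Sigma$, and let $J=\Sigma k_0$. Largeness gives $\Sigma(k_0\circ a)\subseteq J\circ a$ for all $a\subseteq I$, and by induction
\begin{equation}\label{eq:absorb}
\Sigma^n(k_0^{\circ n}\circ a)\subseteq J^{\circ n}\circ a .
\end{equation}
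Thus for $i\in\Sigma^n$ we have
$$
i\circ k_0^{\circ n}\subseteq J^{\circ n}\qquad\text{and}\qquad k_0^{\circ n}\subseteq i^*(k_0^{\circ n}\circ i)\subseteq J^{\circ n}\circ i .
$$
Let $M\subseteq G$ be the monoid generated by the elements $[k]-[k_0]$ with $k\in J$. The inclusions show that each of $[i]$ and $-[i]$ is bounded above by a finite join of elements of $M$ of the same degree. Hence every element of $G_0$ is bounded above by a finite join of elements of $M\cap G_0$. This monoid is finitely generated by Gordan's lemma, and the join of $0$ and its generators is a strong unit.

A nonzero abelian lattice ordered group with a strong unit has a nonzero homomorphism to $\RR$ which preserves joins: divide by a maximal ideal and apply H\"older's theorem. If $G_0\neq0$, extend such a homomorphism to $\tau:G\cong G_0\oplus\Lambda\to\RR$. Then $\tau([a])=\max_{k\in a}\tau([k])$, so $k\mapsto(\sigma(k),\tau([k]))$ is a gauge. By Lemma~\ref{lem:linear}, $\tau$ vanishes on $G_0$, a contradiction.
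\end{proof}

\begin{prop}\label{prop:thin}
Let $h\in\Omega$. If $x\leq_hy$ and $x\leq_hy'$ then
\begin{equation}\label{eq:thin}
d(y,y')=O(|h(y)-h(y')|+1).
\end{equation}
Moreover there is $\lambda_1\in\Lambda^+$ such that $k$ is $i$-large for all $i\in\Sigma$ whenever $\sigma(k)\in\Lambda^{++}:=\lambda_1+\Lambda^+$.
\end{prop}

\begin{proof}
Write $x\circ a=\{y\mid x\leq_hy,\ r(x,y)\in a\}$, so that $(x\circ a)\circ a'=x\circ(a\circ a')$. Keep $k_0$ and $J$ from the last proof, and choose $R$ with $J^*J\subseteq\Sigma^R$.

Let $k$ be $i$-large for all $i\in\Sigma^R$, and let $a=\{k'\in\Sigma^Rk\mid\sigma(k')=\sigma(k)\}$. If $h(x)=h(x')$ and $d(x,x')\leq R$ then $x'\circ k\subseteq x\circ a$. Choose $c'$ with $a\circ c'=k\circ c'$ and put $c=k\circ c'$. By symmetry $x\circ c=x'\circ c$ for all such $x,x'$. It follows by induction that for $k_1,\ldots,k_n\in J$ the set $x\circ c\circ k_1\circ\cdots\circ k_n$ has the form $z\circ c$.

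The kernel congruence of $\mathbb{N}^J\to\Lambda$ is finitely generated, by R\'edei's theorem. So by Lemma~\ref{lem:cancel}, after multiplying $c$ by a homogeneous set, we may also assume that $c\circ k_1\circ\cdots\circ k_n$ depends only on $\sum\sigma(k_j)$.

Now let $y,y'$ be above $x$, within distance $n$ of $x$, and of equal height. Choose $x^-$ with $x\in x^-\circ c\circ k_0^{\circ n}$. By~\eqref{eq:absorb} both points lie in $x^-\circ c\circ J^{\circ n}$, and hence in a single set $z\circ c$. So $d(y,y')=O(1)$. For unequal heights, first ascend from $y$ and $y'$ to a common height, using a finite subset of $\Lambda^+$ which generates $\Lambda$. This proves~\eqref{eq:thin}.

The number $n(\lambda)$ of points above $x$ of height $h(x)+\lambda$ depends only on $\lambda$. It is bounded by~\eqref{eq:thin}, and $n(\lambda+\mu)\geq n(\lambda)$ for $\mu\in\Lambda^+$. Let it be maximal at $\lambda_0$, and put $\lambda_1=\lambda_0+\sigma(k_0)$. If $x_1\in x\circ k_0$, then by counting, every point above $x$ with height in $h(x)+\Lambda^{++}$ is above $x_1$. Thus $\sigma(k)\in\Lambda^{++}$ implies $k\succeq k_0$.
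\end{proof}

In particular $d(x,y)=O(|\sigma(x,y)|+1)$, so $\Lambda\neq0$. The two expressions in~\eqref{eq:S} give the following rules, which we shall iterate along paths.
\begin{enumerate}
\item[(P1)] If $h\in\Omega$, $x\leq_hy$, $\sigma(x,y)\in\Lambda^{++}$ and $d(x,x')=1$, then $x'\leq_hy$.
\item[(P2)] If $(x,z,y)$ is straight, $\sigma(z,y)\in\Lambda^{++}$ and $d(y,y')=1$, then $(x,z,y')$ is straight.
\end{enumerate}

\subsection{Flats}

Let $C$ be the interior of the convex cone spanned by $\Lambda^+$, and fix a nonzero $u\in C\cap\Lambda^{++}$. A finitely generated monoid which generates $\Lambda$ contains all lattice points in some translate of its cone. Hence for each closed convex cone $C'\subseteq C\cup\{0\}$ there is $\kappa>0$ such that
\begin{equation}\label{eq:cone}
\Lambda^{++}\text{ contains all lattice points within distance $T$ of $nu+C'$, provided }n\geq\kappa(T+1).
\end{equation}

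Let $h\in\Omega$. An \textit{$h$-flat} is a set $F\subseteq X$ such that $h:F\to\Lambda$ is bijective, and its inverse $f$ satisfies $f(\lambda)\leq_hf(\mu)$ whenever $\mu-\lambda\in\Lambda^{++}$. We also call $f$ a flat, and extend it to $V$ by rounding to $\Lambda$.
\begin{enumerate}
\item[(F1)] Let $x_0\geq_hx_1\geq_h\cdots$ with $h(x_n)=h(x_0)-nu$. Among the points lying above some $x_n$, any choice of one point of each height is an $h$-flat. Indeed there are exactly $n(\lambda_0)$ such points of each height, and the count in the last proof applies.
\item[(F2)] Flats are uniformly bi-Lipschitz. If $y$ is above some point of $F$ then $d(y,f(h(y)))=O(1)$. Both statements follow from~\eqref{eq:thin}.
\item[(F3)] For each $x\in X$ we have $x\leq_hf(\lambda)$ for all $\lambda$ in some translate of $\Lambda^+$, and in particular for $\lambda=nu$ with $n$ large. To see this apply (P1) along a path from $f(0)$ to $x$.
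\end{enumerate}

\begin{lemma}\label{lem:shadow}
Fix $C'$ as in~\eqref{eq:cone}. Suppose that along a path from $x$ to $y$ the function $h\in\Omega$ stays within distance $T$ of $h(y)-C'$. Then $y$ is within distance $O(T+1)$ of a point above $x$, and hence of $f(h(y))$ for every $h$-flat $f$ through $x$.
\end{lemma}

\begin{proof}
Take $z$ above $x$ of height $h(y)+nu$, with $n=\lceil\kappa(T+1)\rceil$. By (P1) and~\eqref{eq:cone} the whole path is below $z$, so $d(y,z)=O(T+1)$. Now use (F2).
\end{proof}

\section{The Weyl group}\label{sec:weyl}

Let $P_k=\conv(S_k)$, so that $P_{k^*}=-P_k$, and define
$$
W=\{w\in \mathrm{GL}(V)\mid wP_k=P_k\text{ for all }k\in I\}.
$$
The vertices of finitely many $P_k$ generate $\Lambda$. So $W$ is finite and preserves $\Lambda$. In this section we show that $W$ is large.

For $\psi\in V^*$ let $\tau_\psi(k)=\max\psi(P_k)$. This is the gauge of $\psi h$ for every $h\in\Omega$. We have $P_k\subseteq P_i+P_j$ for $k\in ij$. So by~\eqref{eq:thin} the Hausdorff distance between $P_k$ and $P_{k'}$ is $O(|\sigma(k)-\sigma(k')|+1)$. Applying Fekete's lemma to the support functions, for $v\in C$ there is a compact convex set $P(v)$ such that
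$$
P_k/R\to P(v)\qquad\text{as }R\to\infty\text{ and }\sigma(k)/R\to v,
$$
locally uniformly in $v$. The function $N_\psi(v)=\max\psi(P(v))$ is Lipschitz, convex and positively homogeneous on $C$.

\begin{lemma}\label{lem:derivative}
If $N_\psi$ has derivative $\phi$ at some $v\in C$, then $\tau_\phi=\tau_\psi$ and $\phi S=S^{\tau_\psi}$. Consequently $N_\psi$ is a maximum of finitely many linear forms.
\end{lemma}

\begin{proof}
Write $\tau=\tau_\psi$, and fix $i\in I$ and a small $\epsilon>0$. Let $n=\lfloor\epsilon R\rfloor$, and choose $x\leq_hz$ with $\sigma(x,z)=Rv+O(1)$. By (P1), every $x'$ in $xi^n\cup x(i^*)^n$ is below $z$. Therefore
$$
\tau(x,z)-\tau(x',z)=\phi(h(x')-h(x))+o(n),
$$
where $o(n)/n\to0$ as $R\to\infty$ and then $\epsilon\to0$. Taking the minimum over $x'\in x(i^*)^n$ gives $\tau(i)=\tau_\phi(i)$. Now~\eqref{eq:compare} gives $S_i^\tau\leq\phi S_i$.

Next average over the endpoints of all walks from $x$ consisting of $n$ steps with relation $i$. By~\eqref{eq:mono} each step contributes at most the mean of $S_i^\tau$ to the left side, and it contributes exactly the mean of $\phi S_i$ to the right side. Hence $S_i^\tau=\phi S_i$. As finitely many $S_i$ span $V$, this leaves finitely many possibilities for~$\phi$.
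\end{proof}

A \textit{blow-down} is a locally uniform limit
$$
g(v)=\lim_n\frac{h_n'f_n(\lambda_n+R_nv)-h_n'f_n(\lambda_n)}{R_n},
$$
where $h_n,h_n'\in\Omega$, $f_n$ is an $h_n$-flat, and $R_n\to\infty$. By (F2) such limits exist along subsequences and are uniformly Lipschitz maps $V\to V$. They satisfy $g(v'+v)-g(v')\in P(v)$ for $v\in C$. Let $\cW$ be the set of linear blow-downs. By diagonal arguments $\cW$ is compact and contains every derivative of a blow-down.

\begin{prop}\label{prop:weyl}
We have $\cW\subseteq W$, and $P(v)=\conv(Wv)$ for all $v\in C$.
\end{prop}

\begin{proof}
\textit{Step 1.} Let $w\in\cW$, with data as above, and let $f'_n$ be an $h_n'$-flat with $f'_n(\lambda'_n)=f_n(\lambda_n)$. Suppose that $wv\in C\cup\{0\}$. Apply Lemma~\ref{lem:shadow} to $h_n'$ and a path following $f_n$ over the segment from $\lambda_n$ to $\lambda_n+R_nv$. We obtain
\begin{equation}\label{eq:close}
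d\big(f_n(\lambda_n+R_nv),\,f'_n(\lambda'_n+R_nwv)\big)=o(R_n).
\end{equation}
If $wv=0$ this forces $v=0$, so $w$ is invertible. Also a blow-down of $h_nf_n'$ equals $w^{-1}$ on $C$. Thus $\cW=\cW^{-1}$.

\textit{Step 2.} The set $H=\{w'\in\cW\mid w'\cW\subseteq\cW\}$ is a compact submonoid of $\mathrm{GL}(V)$, and hence a group. Taking inverses gives $\cW H=\cW$. We claim that $P(v)=\conv(Hv)$.

Choose a countable dense set of forms $\psi$, each of which has a unique maximiser $m_\psi(v)$ on $P(v)$ for all rational $v\in C$. Fix such a $\psi$, and a point $v\in C$ near which $N_\psi$ is linear. Let $w\in\cW$ and $f_n'$ be as in Step~1. By~\eqref{eq:allvalues} there is $h_n''\in\Omega$ whose increment from $f_n'(\lambda_n')$ to $f_n'(\lambda_n'+2R_nv)$ maximises $\psi$ on the corresponding $P_k$. Let $g$ be a blow-down of $h_n''f_n'$. For $v'$ near $v$ we have
$$
g(v')\in P(v'),\qquad g(2v)-g(v')\in P(2v-v'),\qquad\psi g(2v)=N_\psi(v')+N_\psi(2v-v').
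$$
Hence $g(v')=m_\psi(v')$ for rational $v'$ near $v$.

So $m_\psi$ extends to a locally Lipschitz homogeneous map on the open set where $N_\psi$ is locally linear, and this extension does not depend on $w$. For almost every $v$ it has a derivative $w'$, and $w'v=m_\psi(v)$ maximises $\psi$ on $P(v)$. By~\eqref{eq:close}, a blow-down of $h_n''f_n$ equals $m_\psi\circ w$ near $w^{-1}v$. Thus $w'w\in\cW$ for all $w\in\cW$, and as $1\in\cW$ we get $w'\in H$. Since $\cW v\subseteq P(v)$, the claim follows for almost all $v$, and then for all $v$ by continuity.

\textit{Step 3.} For $w\in\cW$ we have $wP(v)=\conv(wHv)\subseteq\conv(\cW v)\subseteq P(v)$, and likewise for $w^{-1}$. So $N_{\psi w}=N_\psi$ for all $\psi$. By Lemma~\ref{lem:derivative}, $\tau_{\psi w}=\tau_\psi$, that is, $w\in W$. Finally $P(v)$ is $W$-invariant, so $P(v)=\conv(Wv)$.
\end{proof}

Identify $V^*$ with $V$ by a $W$-invariant inner product which is rational on $\Lambda$. Let $W_0$ be the subgroup generated by the reflections of $W$. We take roots to be unit vectors, and call a root positive if it is positive in the order of $V$. Let $C_0$ be the corresponding open chamber and $W_1$ its stabiliser, so that $W=W_0\rtimes W_1$. Since $\sigma(k)$ is the largest element of the $W$-invariant set $P_k$, we have $\Lambda^+\subseteq\overline{C_0}$ and $C\subseteq C_0$.

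\begin{prop}\label{prop:dominant}
For $\phi\in\overline{C_0}$ we have $\phi S=S^{\tau_\phi}$. Moreover $wS_i=S_i$ for $w\in W_1$, and $S_{i^*}=-w_0S_i$.
\end{prop}

\begin{proof}
Let $U=\{\phi\mid\phi S=S^{\tau_\phi}\}$. Since $N_\phi(v)=\max_w\la w\phi,v\ra$, Lemma~\ref{lem:derivative} shows that $U$ meets every $W$-orbit. It also shows that, for $v\in C$ with trivial stabiliser, $U$ contains
$$
D(v)=\{\phi\mid\la\phi,v\ra>\la\phi,wv\ra\text{ for all }w\neq1\}.
$$
Let $d_i$ be the mean of $S_i$. We always have $\phi S_i\geq S_i^{\tau_\phi}$, with equality somewhere on the orbit of $\phi$. Therefore
$$
U=\{\phi\mid\la\phi,d_i\ra\leq\la w\phi,d_i\ra\text{ for all }i\in I,\ w\in W\},
$$
a closed convex cone. If $w$ maps an interior point of $U$ into $U$, then $w$ fixes every $d_i$ and so preserves $U$. Hence $U$ is a union of cones $w\overline{D(v)}$, and is polyhedral.

Let $\alpha$ be normal to a facet of $U$. For every $v$ as above there are $w_1\neq w_2$ with $w_1v-w_2v\in\RR\alpha$. Since $W$ is finite, one pair works for all $v\in V$, and then $w_2w_1^{-1}$ is the reflection in $\alpha^\perp$. Thus $U$ is bounded by reflecting hyperplanes. As it contains $v\in C_0$, it contains $\overline{C_0}$.

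Now choose $\phi\in C_0$ which is injective on $\Lambda$. For $w\in W_1$, the forms $\phi$ and $w^{-1}\phi$ lie in $U$ and have the same gauge, so $wS_i=S_i$. The gauge $i\mapsto\tau_\phi(i^*)$ is $\tau_{-w_0\phi}$, and by~\eqref{eq:S} its limit type is $(S^{\tau_\phi}_{i^*})_i$. So $\la-w_0\phi,S_i\ra=\la\phi,S_{i^*}\ra$.
\end{proof}

For $w\in W$ and $h\in\Omega$, the height function $wh$ has gauge $\sigma$, and it lies in $\Omega$ if $w\in W_1$. If $z\leq_{w_0h}x$ then $\sigma(z,x)-\sigma(z,x')\leq w_0h(x)-w_0h(x')$. When $r(z,x)$ is $i^*$-large, both sides run over the multiset $S_{i^*}=-w_0S_i$ as $x'$ runs over $xi$. This gives a third rule.
\begin{enumerate}
\item[(P3)] If $z\leq_{w_0h}x$, $\sigma(z,x)\in\Lambda^{++}$ and $d(x,x')=1$, then $z\leq_{w_0h}x'$.
\end{enumerate}

\section{The building at infinity}\label{sec:infinity}

We first show that height functions which nearly agree on a long segment agree exactly near its lower end. Maxima refer to the order of $V$.

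\begin{lemma}\label{lem:germ}
There is $\epsilon>0$ such that the following holds for all large $n$. Let $h,h'\in\Omega$, $x\leq_hy$ and $x\leq_{h'}y'$, with $|\sigma(x,y)-2nu|\leq\epsilon n$ and $d(y,y')\leq\epsilon n$. Then $h'-h$ is constant on the ball $B(x,\epsilon n)$, and on every $h$-flat through $x$ it attains its maximum at $x$.
\end{lemma}

\begin{proof}
Let $z$ be the point of height $h(x)+nu$ in an $h$-flat through $x$ and $y$. Applying (P2) along a shortest path from $y$ to $y'$ shows that $(x,z,y')$ is straight. Thus $z$ is above $x$ for both $h$ and $h'$. By (P1), along any path from $x$ on which $h(z)-h$ stays in $\Lambda^{++}$, all points are below $z$ for both functions. So $h'-h$ is constant on such a path.

By~\eqref{eq:cone} this applies to all points of $B(x,\epsilon n)$. It also applies to the points $x_m=f(h(x)-mu)$ of an $h$-flat $f$ through $x$. Any point $x'$ of this flat satisfies $x_m\leq_hx'$ for large $m$, and then $h'(x')-h'(x_m)\leq\sigma(x_m,x')=h(x')-h(x_m)$.
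\end{proof}

By Lemma~\ref{lem:shadow} there is $\epsilon'>0$ such that the conclusions hold at $x=f(\lambda)$ whenever $n$ is large and $h'-h$ varies by at most $\epsilon'n$ on the points $f(\lambda+ju)$, $0\leq j\leq2n$, of an $h$-flat. We shall mostly use the lemma in this form. In particular,
\begin{equation}\label{eq:unique}
\text{if $h'-h$ is bounded on an $h$-flat, then $h'=h$.}
\end{equation}

\begin{lemma}\label{lem:rotate}
Let $h\in\Omega$ and $w\in W$.
\begin{enumerate}
\item[\rm(a)] For each $x\in X$ there are $h'\in\Omega$ and an $h'$-flat through $x$ on which $h'-wh$ is constant.
\item[\rm(b)] For each $h$-flat $F$ there is a unique $h^w\in\Omega$ such that $h^w-wh$ is bounded on $F$. This difference is constant on an $h^w$-flat $F^w$ at Hausdorff distance $O(1)$ from $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a bi-infinite $\leq_{wh}$-chain through $x$ whose steps have gauge $u$. It is straight, so by Lemma~\ref{lem:busemann} and compactness it is a $\leq_{h'}$-chain for some $h'\in\Omega$. By (F1) it lies in an $h'$-flat. Each point of this flat lies straight between two points of the chain, so $h'-wh$ is constant on the flat.

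(b) Apply (a) at $x=f(-nu)$. We obtain $h_n\in\Omega$ and $h_n$-flats, which we parametrise by uniformly Lipschitz maps $g_n$ with $hg_n=\mathrm{id}$. For fixed $\mu$ and large $n$, Lemma~\ref{lem:shadow} applied along $g_n$ from $-nu$ to $\mu$ gives $d(g_n(\mu),f(\mu))=O(1)$. Now pass to a subsequence on which $h_n$ and $g_n$ converge pointwise. Uniqueness follows from~\eqref{eq:unique}.
\end{proof}

We take $F^1=F$.

\begin{prop}\label{prop:fold}
Let $h,h'\in\Omega$ and let $F$ be an $h$-flat.
\begin{enumerate}
\item[\rm(a)] Fix $R$. Call $x\in F^w$ \emph{$w$-good} if $h'-h^w$ is constant on $B(x,R)$ and attains its maximum over $F^w$ at $x$. Every point of $F$ is within distance $K$ of a $w$-good point for some $w\in W$, where $K$ depends only on $R$.
\item[\rm(b)] There are $w\in W$ and an $h$-flat on which $h'-wh$ is bounded.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Otherwise, take counterexamples with $K=R_n\to\infty$ and form a blow-down based at the offending points. By Rademacher's theorem and Proposition~\ref{prop:weyl}, it has a derivative $w\in W$ at a point $v$ as close to $0$ as we please. Then for small $t>0$ and large $n$, Lemma~\ref{lem:germ} applies to $h_n'-h_n^w$ on a segment of $F_n^w$ with $2\lfloor tR_n\rfloor$ steps, starting near $f_n(\lambda_n+R_nv)$. This produces a $w$-good point, a contradiction.

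(b) By (a) there is $w$ such that the set $Z\subseteq F^w$ on which $h'-h^w$ is maximal comes within distance $O(1)$ of $f(nu)$ for infinitely many $n$. If $x\in Z$, $z\in F^w$ and $z\leq_{h^w}x$, then $h'(x)-h'(z)\leq h^w(x)-h^w(z)$. So $z\in Z$ and $z\leq_{h'}x$. By (F1), $Z$ lies in an $h'$-flat.

Apply Lemma~\ref{lem:rotate}(b) to this flat and $w^{-1}$, obtaining $h''$ and an $h''$-flat $F''$. Then $h''-h$ is bounded on $Z$. Fix $x\in F''$. For infinitely many $n$ we have $x\leq_hf(nu)$ by (F3), and also $x\leq_{h''}y_n$ for a point $y_n\in F''$ within distance $O(1)$ of $f(nu)$. Lemma~\ref{lem:germ} gives $h''=h$, so $F''$ is the required flat.
\end{proof}

\begin{cor}\label{cor:polytope}
Each $P_k$ lies within distance $O(1)$ of $\conv(W\sigma(k))$.
\end{cor}

\begin{proof}
We may assume $\sigma(k)\neq0$. Take $x\leq_hy$ with $r(x,y)=k$, an $h$-flat $F$ through both, and $h'\in\Omega$. By Proposition~\ref{prop:fold}(a) there are vectors $c_w$ such that each point of $F$ satisfies $h'=wh+c_w+O(1)$ for some label $w$. Follow $F$ over the segment from $h(x)$ to $h(y)$, always jumping to the last point with the current label and then taking one step. There are at most $|W|$ jumps, so $h'(y)-h'(x)$ is within $O(1)$ of $\conv(W\sigma(k))$. Now use~\eqref{eq:allvalues}.
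\end{proof}

\begin{lemma}\label{lem:below}
Let $\phi\in\overline{C_0}$, $w\in W$ and $h,h'\in\Omega$. If $\la\phi,wh'-h\ra$ is bounded on an $h$-flat, then it is bounded below on $X$. If moreover $w=1$ and $\phi$ is rational, then it is zero.
\end{lemma}

\begin{proof}
Choose $w_1\in W_1$ with $\la\phi,w_1u\ra=\max\la\phi,Wu\ra$. Replacing $(h,\phi,w)$ by $(w_1^{-1}h,w_1^{-1}\phi,w_1^{-1}w)$ and using Lemma~\ref{lem:rotate}(b), we may assume $w_1=1$. Given $x$, the point $y=f(h(x)+nu)$ of the flat is above $x$ for large $n$. Corollary~\ref{cor:polytope} gives
$$
\la\phi,wh'(y)-wh'(x)\ra\leq\la\phi,h(y)-h(x)\ra+O(|\phi|),
$$
which is the first claim.

In the second case $\phi h'-\phi h$ attains a minimum, say at $x$. Both $\phi h$ and $\phi h'$ have gauge $\tau_\phi$, so $x\leq_{\phi h}z$ implies $x\leq_{\phi h'}z$. By Proposition~\ref{prop:dominant} both have the limit type of the stable gauge $\tau_\phi$. If $r(x,z)$ is $i$-large for $\tau_\phi$, equality therefore holds in~\eqref{eq:compare} on $xi$ for both functions. Thus $\phi h'-\phi h$ is constant, and it vanishes at $o$.
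\end{proof}

Define $\delta(h,h')=w$ if $h-wh'$ is bounded on some $h$-flat. Such a $w\in W$ exists by Proposition~\ref{prop:fold}(b). By (F2) and (F3), $h-wh'$ is then bounded on every $h$-flat over a translate of $\Lambda^+$, so $w$ is unique. Fix $h_0\in\Omega$ and let $\Omega_0=\{h\mid\delta(h_0,h)\in W_0\}$.

\begin{thm}\label{thm:spherical}
The pair $(\Omega_0,\delta)$ is a building of type $W_0$, and $\Omega$ is the disjoint union of the sets $w\Omega_0$ with $w\in W_1$. If $\delta(a,b)$ is a simple reflection $s$ with root $\alpha$, then $a-b$ takes values in $\RR\alpha$, and $\la\alpha,a+b\ra$ is bounded above on $X$.
\end{thm}

\begin{proof}
Lemma~\ref{lem:below} for rational $\phi\in\overline{C_0}\cap\alpha^\perp$ gives $a-b\in\RR\alpha$. So $sb-a=-\la\alpha,a+b\ra\alpha$, and the same lemma for $\phi\in C_0$ gives the upper bound.

By~\eqref{eq:unique} and Lemma~\ref{lem:rotate}, we have $\delta(h,h')=1$ if and only if $h=h'$, and $\delta(h',h)=\delta(h,h')^{-1}$. Let $\delta(h,a)=w$, $\delta(a,b)=s$ and $\delta(h,b)=w'$. Evaluating $a-b$ on an $h$-flat shows that $w^{-1}-w'^{-1}$ has image in $\RR\alpha$, so $w'\in\{w,ws\}$. If $w'=w\in W_0$ then $\la\alpha,a+b\ra$ equals $2n\la w\alpha,u\ra$ at $f(nu)$ up to a bounded error, which forces $\ell(ws)<\ell(w)$. Finally $a=h^{w^{-1}}$ for a suitable flat, and $b=h^{sw^{-1}}$ satisfies $\delta(a,b)=s$ and $\delta(h,b)=ws$.

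These are the axioms of a building. They also show that $\delta(h,h')\in W_0$ if and only if $h$ and $h'$ are joined by a gallery. The decomposition of $\Omega$ follows from $\delta(h,wh')=\delta(h,h')w^{-1}$ for $w\in W_1$.
\end{proof}

\section{Panel trees}\label{sec:trees}

We now call the elements of $\Omega_0$ chambers. Let $\pi$ be a panel of type $s$, and let $\alpha=\alpha_s$ be the simple root. The group $\la\alpha,\Lambda\ra$ is discrete, because $s$ preserves $\Lambda$. For distinct $a,b\in\pi$ define
$$
(a|b)=\max_X\la\alpha,a+b\ra,\qquad m_x(a,b)=\tfrac12\big((a|b)-\la\alpha,a(x)+b(x)\ra\big)\geq0,
$$
and let $m_x(a,a)=\infty$. In a tree, $m_x(a,b)$ would be the distance from $x$ to the line with ends $a$ and $b$. We have
\begin{equation}\label{eq:adjacent}
sb(x)-a(x)=\big(2m_x(a,b)-(a|b)\big)\alpha .
\end{equation}
For a gallery $a_0,\ldots,a_n$ of reduced type $(s_1,\ldots,s_n)$, let $\gamma_j$ be the positive root $s_1\cdots s_{j-1}\alpha_{s_j}$. The gallery is \textit{tight at $x$} if $m_x(a_{j-1},a_j)=0$ for all $j$.

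\begin{lemma}\label{lem:flow}
Suppose that $\mu=a_0(y)-a_0(x)$ is a vertex of $P_{r(x,y)}$ and that $\la\gamma_j,\mu\ra\geq0$ for all $j$. Then $m_y(a_0,a_1)\leq m_x(a_0,a_1)$. If the gallery is tight at $x$ then it is tight at $y$.
\end{lemma}

\begin{proof}
The vector $a_1(y)-a_1(x)$ lies in $P_{r(x,y)}\cap(\mu+\RR\gamma_1)=[s_1\mu,\mu]$. This gives the inequality, and equality holds only if the vector is the vertex $s_1\mu$. Now use induction.
\end{proof}

In particular the set where a gallery is tight is closed under ascent for $a_0$. By (F3):
\begin{equation}\label{eq:deep}
\text{a gallery which is tight somewhere is tight at $f(nu)$ for large $n$, for every $a_0$-flat $f$.}
\end{equation}
So if $m(a,b)$ is constant on a $b$-flat then it vanishes there. By Lemma~\ref{lem:rotate}(a) with $w=s$:
\begin{equation}\label{eq:antipode}
\text{for all $x\in X$ and $a\in\pi$ there is $b\in\pi$ with $m_x(a,b)=0$.}
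\end{equation}
Moreover every zero of $m(a,b)$ lies on a $b$-flat consisting of zeros. Indeed, descend from it for $\leq_{sa}$ by steps of gauge $u$. By Lemma~\ref{lem:flow} the resulting chain consists of zeros, so by~\eqref{eq:adjacent} it is a $\leq_b$-chain, and (F1) applies.

\begin{lemma}\label{lem:L}
There is a constant $L>0$ such that if $m_x(a,b)=0$ and $m_x(b,c)\geq L$, then $m_x(a,c)=0$.
\end{lemma}

\begin{proof}
We may assume that $a,b,c$ are distinct. Let $F$ be a $b$-flat through $x$ on which $m(a,b)=0$. Then $b^s=a$, and $m(a,b)$ also vanishes on $F^s$. Up to additive constants,
$$
c-b=-2m(a,c)\alpha\ \text{ on }F,\qquad c-a=-2m(b,c)\alpha\ \text{ on }F^s.
$$
Apply Proposition~\ref{prop:fold}(a) with $h'=c$. Since $c-b\in\RR\alpha$, for $R$ sufficiently large only $w=1$ and $w=s$ occur. A $1$-good point minimises $m(a,c)$ on $F$, and this minimum is $O(1)$ by~\eqref{eq:deep} applied to $F^s$. Similarly $m(b,c)=O(1)$ at $s$-good points. Hence $\min\{m(a,c),m(b,c)\}=O(1)$ on $F$.

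Let $y\in F$ with $m_y(b,c)\geq L$. If $L$ is large then $m(a,c)=O(1)$ on a long segment of $F$ starting at $y$. By Lemma~\ref{lem:germ}, the function $m(a,c)-m(a,b)$ is constant on a large ball about $y$, and equals $\min_Fm(a,c)$ there. Among these points $y$ are the points of $F$ near $f^s(nu)$ with $n$ large, where $f^s$ parametrises $F^s$. At $f^s(nu)$ both $m(a,c)$ and $m(a,b)$ vanish, so the minimum is $0$. Now take $y=x$.
\end{proof}

\begin{prop}\label{prop:closing}
Every gallery of reduced type is tight at some point. If $\delta(\xi,\eta)=w$, then the vector $[\xi|\eta]=\sum_j(a_{j-1}|a_j)\gamma_j$ lies in $\Lambda$ and is the same for all minimal galleries from $\xi$ to $\eta$. For each such gallery,
\begin{equation}\label{eq:vector}
\bm_x(\xi,\eta):=\sum_jm_x(a_{j-1},a_j)\gamma_j=\tfrac12\big(w\eta(x)-\xi(x)+[\xi|\eta]\big).
\end{equation}
\end{prop}

\begin{proof}
By induction $a_0,\ldots,a_{n-1}$ is tight at some $x$. By~\eqref{eq:antipode} choose $b$ in the last panel so that $a_0,\ldots,a_{n-1},b$ is tight at $x$. This gallery is then tight at $y=f(tu)$ for large $t$, where $f$ is an $a_0$-flat. Now $\delta(a_0,b)=\delta(a_0,a_n)=w$ and $w\alpha_{s_n}$ is negative, so $\la\alpha_{s_n},b(y)+a_n(y)\ra\to-\infty$ as $t\to\infty$. Thus eventually $m_y(b,a_n)\geq L$, and $m_y(a_{n-1},a_n)=0$ by Lemma~\ref{lem:L}.

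For a fixed gallery, \eqref{eq:vector} follows by telescoping~\eqref{eq:adjacent}. By~\eqref{eq:deep}, two minimal galleries from $\xi$ to $\eta$ are tight at a common point $x$, and both give $[\xi|\eta]=\xi(x)-w\eta(x)$.
\end{proof}

The next lemma is where the intersection numbers remove the bounded error $L$.

\begin{lemma}\label{lem:nested}
Fix $x\in X$ and $T\geq0$, and for $a\in\pi$ let $\pi_a=\{g\in\pi\mid m_x(a,g)\leq T\}$. No set $\pi_a$ is properly contained in another.
\end{lemma}

\begin{proof}
Fix $k$ with $\sigma(k)=\lambda=nu$, where $n$ is large compared with $T$ and $L$. For $a,g\in\pi$ let
$$
Z(a)=\{z\in xk^*\mid a(x)-a(z)\in\lambda-[0,2T]\alpha\},\qquad Y(g)=\{z\in xk^*\mid g(x)-g(z)=s\lambda\}.
$$
All chambers have type $S$, so the finite cardinality $|Z(a)|$ is independent of $a$, and $Y(g)\neq\emptyset$. It therefore suffices to prove the following two claims, for then $\pi_a\subsetneq\pi_c$ would give $Z(a)\subsetneq Z(c)$.

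\textit{Claim 1: If $z\in Y(g)$, then $z\in Z(a)$ if and only if $g\in\pi_a$.} Both conditions fail for $a=g$. Otherwise~\eqref{eq:adjacent} and Lemma~\ref{lem:flow} give
$$
a(x)-a(z)=\lambda-2\big(m_x(a,g)-m_z(a,g)\big)\alpha,\qquad 0\leq m_z(a,g)\leq m_x(a,g).
$$
So $g\in\pi_a$ implies $z\in Z(a)$. Conversely let $z\in Z(a)$, and choose $b$ with $m_x(b,g)=0$. Then $m_z(b,g)=0$ and $b(x)-b(z)=\lambda$, whence $m_z(a,b)\geq\la\alpha,\lambda\ra-T\geq L$. By Lemma~\ref{lem:L} we have $m_z(a,g)=0$, and so $m_x(a,g)\leq T$.

\textit{Claim 2: Each $z\in Z(a)$ lies in some $Y(g)$.} Using a flat, choose a straight sequence $z=y_0,\ldots,y_n=x$ whose steps have gauge $u$. Let $Q=\conv(Wu)$. By Corollary~\ref{cor:polytope}, the vectors $a(y_j)-a(z)$ and $a(x)-a(y_j)$ lie within $O(1)$ of $jQ$ and $(n-j)Q$ respectively. Their sum is $nu+O(T)$ and $u$ is a vertex of $Q$, so $a(y_j)-a(z)=ju+O(T+1)$. By Lemma~\ref{lem:shadow} there is $x'$ with $z\leq_ax'$ and $d(x,x')=O(T+1)$.

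By~\eqref{eq:antipode} there is a gallery $a,g,\ldots,\eta$ which is tight at $z$, and whose type is a reduced word for $w_0$ beginning with $s$. It is tight at $x'$, so $z\leq_{w_0\eta}x'$ by~\eqref{eq:vector}. By (P3) we get $z\leq_{w_0\eta}x$. Hence
$$
2\bm_x(a,\eta)=\lambda-(a(x)-a(z))\in\RR\alpha .
$$
The roots $\gamma_j$ with $j\geq2$ are positive and different from the simple root $\alpha$, so the gallery $g,\ldots,\eta$ is tight at $x$. It is also tight at $z$. Therefore $g(x)-g(z)=sw_0(\eta(x)-\eta(z))=s\lambda$.
\end{proof}

\begin{thm}\label{thm:tree}
For distinct $a,b,c,d\in\pi$, the minimum of the three sums
$$
m_x(a,b)+m_x(c,d),\qquad m_x(a,c)+m_x(b,d),\qquad m_x(a,d)+m_x(b,c)
$$
is attained at least twice.
\end{thm}

\begin{proof}
The differences between the sums do not depend on $x$. Call a quadruple \textit{bad} if the conclusion fails, and call the largest sum minus the smallest its \textit{spread}.

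We first show that bad quadruples have bounded spread. Suppose that the first sum exceeds the third by a large amount. On a flat where $m(a,c)=0$, the function $m(a,b)-m(b,c)$ is $-\la\alpha,a\ra$ plus a constant. So at some point of this flat both $m(a,b)-m(b,c)$ and $m(c,d)-m(a,d)$ are at least $L$. At this point Lemma~\ref{lem:L} gives $m(b,c)=0$, $m(a,d)=0$, and then $m(b,d)=0$. Thus the quadruple is not bad.

Spreads lie in a discrete set. Suppose that there is a bad quadruple, and choose one of maximal spread $M$. Label it so that the first sum is largest and the third is smallest. Let $x=f(nu)$, with $f$ a $d$-flat and $n$ large, and write $m=m_x$. By~\eqref{eq:deep}, $m(d,\cdot)$ vanishes at $a,b,c$, and $T=m(b,c)$ is at least $L$. We have
$$
m(a,c)>T\qquad\text{and}\qquad m(a,b)=T+M.
$$
Thus $b\in\pi_c\setminus\pi_a$. By Lemma~\ref{lem:nested} there is $g$ with $m(a,g)\leq T<m(c,g)$. Then $g\notin\{a,b,c,d\}$, and $m(d,g)=0$ by Lemma~\ref{lem:L}. Since
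$$
m(a,b)+m(c,g)>m(a,g)+m(b,c)+M,
$$
the quadruple $a,b,c,g$ is not bad. So $m(a,c)+m(b,g)=m(a,g)+T$, and hence $m(b,g)<m(a,g)\leq T$. The three sums of $a,b,g,d$ are $m(a,b)$, $m(a,g)$ and $m(b,g)$. This quadruple is therefore bad, with spread greater than $M$, a contradiction.
\end{proof}

\section{Construction of the Euclidean building}\label{sec:building}

\subsection{Points}

Let $\Delta$ be the set of maps $p:\Omega_0\to V$ which satisfy the following conditions on every panel $\pi$, with root $\alpha$.
\begin{enumerate}
\item[(V1)] We have $p(a)-p(b)\in\RR\alpha$ for $a,b\in\pi$.
\item[(V2)] We have $m_p(a,b):=\frac12((a|b)-\la\alpha,p(a)+p(b)\ra)\geq0$ for distinct $a,b\in\pi$.
\item[(V3)] For each $a\in\pi$ there is $b\in\pi$ with $m_p(a,b)=0$.
\end{enumerate}
Again $m_p(a,a)=\infty$. By Theorem~\ref{thm:spherical} and~\eqref{eq:antipode}, the rule $(\iota x)(h)=h(x)$ defines a map $\iota:X\to\Delta$. By (V1) the component of $p(\zeta)$ in $V^{W_0}$ is independent of $\zeta$, and it splits off as a factor of $\Delta$.

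We define tightness at $p$ as before. Formula~\eqref{eq:vector} holds with $p(\xi),p(\eta)$ in place of $\xi(x),\eta(x)$, so tightness of a minimal gallery depends only on its ends. By (V3) a tight gallery extends to a tight gallery of any longer reduced type. Two chambers are \textit{$p$-opposite} if they are opposite and tight at $p$. If an apartment $A$ of $\Omega_0$ contains such a pair then all of its pairs are tight, because every adjacent pair lies on a minimal gallery between the two. Let $\Delta_A$ be the set of $p$ at which $A$ is tight. These sets cover $\Delta$.

Fix $p\in\Delta$. The relation $m_p(a,b)>0$ is an equivalence relation on each panel. For suppose that $m_p(a,b)>0$, $m_p(a,c)>0$ and $m_p(b,c)=0$, and choose $d$ with $m_p(a,d)=0$. The differences of the three sums in Theorem~\ref{thm:tree} are the same at $p$ as at $x$, and we contradict that theorem. We call the classes \textit{directions}. By~\eqref{eq:vector}:
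\begin{enumerate}
\item[(O1)] If $\xi$ is $p$-opposite some chamber of a panel $\pi$, then it is $p$-opposite exactly those chambers of $\pi$ which are not in the direction of $\proj_\pi\xi$.
\end{enumerate}

For $Y\subseteq\Omega_0$, let $Y^{\op}$ be the set of chambers $p$-opposite some member of $Y$. Let $Y\Pi_s$ be the union of the $s$-panels meeting $Y$, and let $\Pi_v=\Pi_{s_1}\cdots\Pi_{s_n}$ for a reduced word of $v$. Thus $Y\Pi_v$ consists of the chambers at Weyl distance at most $v$, in the Bruhat order, from a member of $Y$.

Let $\xi,\eta$ be $p$-opposite, and let $\xi'$ be the $s^*$-neighbour of $\xi$ in their apartment. By (O1), every chamber in the $s$-panel of $\eta$ is $p$-opposite $\xi$ or $\xi'$. Hence
\begin{equation}\label{eq:shift}
Y^{\op}\Pi_s=(Y\Pi_{s^*})^{\op}.
\end{equation}
Using~\eqref{eq:shift} and (O1), induction along a gallery starting in $A$ gives:
\begin{enumerate}
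\item[(O2)] If $p\in\Delta_A$, then every chamber is $p$-opposite some chamber of $A$.
\end{enumerate}

\subsection{The residue at a point}

Write $\xi\sim\xi'$ if $\xi^{\op}=\xi'^{\op}$. By (O1), chambers in the same direction are equivalent. Every set $Y^{\op}$ is a union of $\sim$-classes, and if it meets a panel then it omits at most one direction. By~\eqref{eq:shift} the same is true of the sets $Y^{\op}\Pi_{s_1}\cdots\Pi_{s_n}$.

\begin{lemma}\label{lem:branch}
Let $p\in\Delta_A$, let $\zeta_0,\zeta_1\in A$ be adjacent, and let $\zeta'$ be a chamber of their panel in the direction of $\zeta_0$. Let $H$ be the half-apartment of $A$ containing $\zeta_1$ but not $\zeta_0$, and let $A'$ be the apartment containing $H$ and $\zeta'$. Then $p\in\Delta_{A'}$, and the isomorphism $\theta\mapsto\theta'$ from $A$ to $A'$ fixing $H$ satisfies $\theta\sim\theta'$.
\end{lemma}

\begin{proof}
The opposite of $\zeta_0$ in $A$ lies in $H$ and is $p$-opposite $\zeta'$. So $p\in\Delta_{A'}$. The equivalence holds on $H$ and for $\theta=\zeta_0$. We proceed along galleries in $A\setminus H$. Let $\theta_1,\theta\in A\setminus H$ be $t$-adjacent, with $\theta_1\sim\theta_1'$. By symmetry it suffices to show that $\theta^{\op}\subseteq\theta'^{\op}$.

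Suppose that $\eta\in\theta^{\op}\setminus\theta'^{\op}$. By~\eqref{eq:shift} the $t^*$-panel of $\eta$ meets $\theta_1^{\op}=\theta_1'^{\op}$, and hence meets $\theta'^{\op}$. By (O1) the projection of $\theta'$ onto this panel is in the direction of $\eta$, and so lies in $\theta^{\op}$. Thus $\theta'\in\theta^{\op}\Pi_{w_0t}$.

The half-apartment of $A$ containing $\theta$ but not $\theta_1$ differs from $A\setminus H$, so it contains a chamber $\chi\in H$. Let $\theta'=\chi_0,\ldots,\chi_n=\chi$ be a minimal gallery in $A'$ and let $v_j=\delta(\theta',\chi_j)$, so that $\ell(tv_j)=j+1$. We claim that
$$
\chi_j\in Y_j:=\theta^{\op}\Pi_{w_0tv_j}\qquad\text{for all }j.
$$
This holds for $j=0$. If it holds for $j$, then $Y_{j+1}$ meets the panel of $\chi_j$ and $\chi_{j+1}$. These lie in different directions, so $Y_{j+1}$ contains one of them.

If $\chi_j\in Y_{j+1}$, then $Y_{j+1}\Pi_{v_j^{-1}}\Pi_t$ contains $\theta_1'$, hence $\theta_1$, hence $\theta$. This joins $\theta$ to an opposite chamber by a gallery of length at most $\ell(w_0)-1$, which is impossible. The claim follows. But $\chi\in Y_n$ is impossible for the same reason, since $\chi$ is at gallery distance $n$ from $\theta$.
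\end{proof}

\begin{lemma}\label{lem:residue}
Let $\xi\in\Omega_0$. For every chamber $\zeta$ there is $\xi'\sim\xi$ such that $(\xi',\zeta)$ is tight at $p$, and $\omega_\xi(\zeta)=\delta(\xi',\zeta)$ is independent of the choice of $\xi'$. On each $s$-panel, $\omega_\xi$ takes a value $v$ on one direction and the value $vs>v$ on all other directions.
\end{lemma}

\begin{proof}
Suppose that two choices $\xi',\xi''$ give $v',v''$. Extend a tight gallery from $\xi'$ to $\zeta$ until it reaches some $\eta\in\xi^{\op}$. Then $w_0=\delta(\xi'',\eta)=vv'^{-1}w_0$ for some $v\leq v''$. So $v'\leq v''$, and equality follows by symmetry.

Suppose that $\xi'$ works for some chamber of an $s$-panel $\pi$. Then it works for $\zeta_0=\proj_\pi\xi'$, with a value $v<vs$, and for every chamber outside the direction of $\zeta_0$, with value $vs$. For $\zeta'$ in the direction of $\zeta_0$, apply Lemma~\ref{lem:branch} to a tight apartment containing $\xi'$ and $\zeta_0$. This gives the value $v$ at $\zeta'$. Existence now follows by connectedness.
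\end{proof}

\subsection{Apartments}

\begin{prop}\label{prop:chart}
Let $A$ be an apartment of $\Omega_0$ and let $\xi\in A$. The map $p\mapsto p(\xi)$ is a bijection $\Delta_A\to V$, under which $\iota(X)\cap\Delta_A$ corresponds to $\Lambda$.
\end{prop}

\begin{proof}
Let $p\in\Delta_A$ and $\zeta\in\Omega_0$. For $\eta\in A$ opposite $\zeta$, two applications of~\eqref{eq:vector} give
$$
p(\zeta)=g_\eta(p(\xi))-2\bm_p(\zeta,\eta),
$$
with $g_\eta\in W_0\ltimes\Lambda$ independent of $p$. By (O2),
\begin{equation}\label{eq:min}
p(\zeta)=g_\eta(p(\xi))\ \text{ for some }\eta,\qquad\la\phi,p(\zeta)\ra=\min_\eta\la\phi,g_\eta(p(\xi))\ra\ \text{ for all }\phi\in\overline{C_0}.
\end{equation}
So the map is injective. Its image is closed: if $p_n(\xi)$ converges then $p_n$ converges pointwise, and (V3) passes to the limit because a given chamber is $p_n$-opposite a fixed chamber of $A$ for infinitely many $n$.

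We show that the image is open. For $v\in\overline{C_0}$ define
\begin{equation}\label{eq:move}
p_v(\zeta)=p(\zeta)+\omega_\xi(\zeta)^{-1}v .
\end{equation}
Consider a panel on which $\omega_\xi$ takes the values $w<ws$, and let $c=\la w\alpha,v\ra\geq0$. Then (V1) holds for $p_v$. The number $m_{p_v}(a,b)$ equals $m_p(a,b)-c$, $0$ or $m_p(a,b)+c$, according as two, one or none of $a,b$ have the value $w$. So (V3) holds. By~\eqref{eq:min} the values of $p$ lie in finitely many cosets of $\Lambda$, so the positive values of $m_p$ are bounded away from $0$. Thus (V2) holds for small $v$. On $A$ we have $\omega_\xi=\delta(\xi,\cdot)$, so $p_v\in\Delta_A$, and $p_v(\xi)=p(\xi)+v$. The other chambers of $A$ give the remaining directions in~$V$.

Let $\eta$ be opposite $\xi$ in $A$. The set of $x\in X$ at which $A$ is tight is nonempty by Proposition~\ref{prop:closing}. By Lemma~\ref{lem:flow} it is closed under ascent for $\xi$ and under descent for $w_0\eta$, so $\xi$ maps it onto $\Lambda^+-\Lambda^+=\Lambda$. In particular the image is nonempty, and hence equals $V$.
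\end{proof}

By~\eqref{eq:min}, each map $p(\xi)\mapsto p(\zeta)$ is continuous and is given piecewise by elements of $W_0\ltimes\Lambda$. Hence for $p,q\in\Delta_A$ and $\lambda=q(\xi)-p(\xi)$ we have
\begin{equation}\label{eq:convex}
W_0\lambda\subseteq\{q(\zeta)-p(\zeta)\mid\zeta\in\Omega_0\}\subseteq\conv(W_0\lambda).
\end{equation}
Every point of $\Delta$ is therefore uniformly close to a point of $\iota(X)$, as a function on $\Omega_0$. For arbitrary $p,q\in\Delta$ the function $q-p$ is thus bounded, and so takes finitely many values. The metric
$$
\|q-p\|=\max_\zeta|q(\zeta)-p(\zeta)|
$$
is Euclidean on each $\Delta_A$.

\begin{lemma}\label{lem:two}
For $p,q\in\Delta$ there is $\zeta$ such that $q(\zeta)-p(\zeta)$ lies in $\overline{C_0}$ and has norm $\|q-p\|$. For any such $\zeta$, if $\zeta\in A$ and $p\in\Delta_A$ then $q\in\Delta_A$.
\end{lemma}

\begin{proof}
Let $\mu=q(a)-p(a)$ have maximal norm, and let $b$ be $s$-adjacent to $a$. Then $\mu'=q(b)-p(b)$ lies in $[s\mu,\mu]$, and
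$$
2m_p(a,b)-2m_q(a,b)=\la\alpha,\mu+\mu'\ra .
$$
If $\la\alpha,\mu\ra<0$, choosing $b$ with $m_q(a,b)=0$ forces $\mu'=s\mu$. Repeating this gives the first claim. If $\la\alpha,\mu\ra\geq0$ and $m_p(a,b)=0$, then $m_q(a,b)=0$ and $\mu'=s\mu$. Induction along a minimal gallery in $A$ starting at $\zeta$ gives the second claim.
\end{proof}

\begin{thm}\label{thm:building}
The set $\Delta$ is a Euclidean building with apartments $\Delta_A$. The transition maps between the charts of Proposition~\ref{prop:chart} lie in $W_0\ltimes\Lambda$.
\end{thm}

\begin{proof}
Close these charts under $W_0\ltimes V$. We check the conditions of Theorem~\ref{thm:axioms}. Condition (A1) is clear, and (A3) follows from Lemma~\ref{lem:two}.

For (A2), let $\zeta,\zeta'$ be opposite in $A'$ and let $\phi\in C_0$. Then $Z=\Delta_A\cap\Delta_{A'}$ is the zero set in $\Delta_A$ of the nonnegative function
$$
2\la\phi,\bm_p(\zeta,\zeta')\ra=\la\phi,[\zeta|\zeta']\ra-\la\phi,p(\zeta)\ra-\la-w_0\phi,p(\zeta')\ra .
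$$
By~\eqref{eq:min} this function is convex. Two distinct elements of $W_0\ltimes\Lambda$ which agree on a hyperplane differ by a reflection. So there is a finite arrangement of walls on whose closed faces $p(\zeta)$ and $p(\zeta')$ are affine. Thus $Z$ is a convex union of closed faces, and so it is a finite intersection of half-spaces bounded by walls. On $Z$ the function $\la\phi,p(\zeta)\ra$ is both concave and convex, for each $\phi\in C_0$. Hence $p(\zeta)$ is affine on $Z$, and is given by the map $g_\eta$ which gives it on a face of $Z$ of maximal dimension.

The sectors with vertex $p$ are the sets $Q(p,\xi)=\{q\in\Delta_A\mid q(\xi)-p(\xi)\in\overline{C_0}\}$, where $\xi\in A$ and $p\in\Delta_A$. By Lemma~\ref{lem:two} this set does not depend on $A$. By~\eqref{eq:move} its germ determines, and is determined by, the function $\omega_\xi$. Since $\xi^{\op}$ is the set on which $\omega_\xi=w_0$, the sectors $Q(p,\xi)$ and $Q(p,\xi')$ have the same germ if and only if $\xi\sim\xi'$. Now (GG) follows from Lemma~\ref{lem:residue}.

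If $Q(p,\xi)$ and $Q(p,\zeta)$ have opposite germs, then $\xi$ and $\zeta$ are equivalent to $p$-opposite chambers, and so are themselves $p$-opposite. The apartment they span contains both sectors, and it is unique by (A2). This is (CO).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Proposition~\ref{prop:chart} we have $\iota(X)=\Delta_\Lambda$. Let $r(x,y)=k$ and let $\lambda$ represent $\bd(\iota x,\iota y)$. Combining~\eqref{eq:allvalues}, \eqref{eq:convex} and $\Omega=W_1\Omega_0$ gives $P_k=\conv(W\lambda)$. Since $\sigma(k)$ is the largest vertex of $P_k$,
\begin{equation}\label{eq:final}
\sigma(x,y)\text{ is the largest element of the $W$-orbit of }\bd(\iota x,\iota y).
\end{equation}
In particular $\|\iota x-\iota y\|=|\sigma(x,y)|$, and (a) follows from~\eqref{eq:thin}. The set $E=\sigma^{-1}(0)$ is finite by~\eqref{eq:thin}. It describes the fibres of $\iota$, so it is closed. This proves (b).

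For (c) we must show that $\sigma(k)=\sigma(k')$ if and only if $kE=k'E$. One direction is clear. For the other, take $\xi\in\Omega_0$, and points $y\in xk$ and $y'\in xk'$ above $x$ for $\xi$. By Lemma~\ref{lem:two}, the points $\iota y$ and $\iota y'$ lie in a common $\Delta_A$ with $\xi\in A$. They have the same coordinate, so they are equal, and $k'\in kE$.

Finally, a bounded subset of $\Delta$ is covered by convex hulls, taken in apartments, of subsets of a bounded and hence finite part of $\iota(X)$. So $\Delta$ is locally compact.
\end{proof}

\section{Applications}

\subsection{Bose--Mesner algebras}

The number of relations of a general scheme can grow exponentially with the distance, as it does for a free group. Commutativity excludes this, and also gives an analogue of the Satake embedding.

\begin{cor}
The cardinality $|\Sigma^n|$ is bounded above and below by positive multiples of $n^{\dim V}$. The Bose--Mesner algebra of the quotient of $X$ by $E$ embeds in the Laurent polynomial ring $\CC[\Lambda]$. In particular, if $\{e\}$ is the only finite closed subset, then the Bose--Mesner algebra of $X$ is an integral domain.
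\end{cor}

\begin{proof}
By~\eqref{eq:final} the cosets $kE$ correspond bijectively to the $W$-orbits in $\Lambda$, and they have bounded size. The first claim now follows from part (a) of the Main Theorem.

Any $h\in\Omega$ descends to a height function on the quotient, say of type $\overline S$. The adjacency operator of $kE$ multiplies the function $x\mapsto e^{h(x)}\in\CC[\Lambda]$ by $\sum_{\mu\in\overline S_{kE}}e^\mu$. This defines an algebra homomorphism. It is injective because the leading exponents $\sigma(k)$ are distinct for distinct cosets.
\end{proof}

\subsection{Gelfand pairs}

\begin{cor}\label{cor:gelfand}
Let $G$ be a noncompact, compactly generated, locally compact group, and let $K$ be a compact open subgroup such that $(G,K)$ is a Gelfand pair. Then $G$ acts continuously, properly and cocompactly by isometries on a locally compact Euclidean building $\Delta$. The group $K$ has finite index in the stabiliser of a lattice point, and $G$ is transitive on the pairs of lattice points whose vector distance lies in any given $W$-orbit.
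\end{cor}

\begin{proof}
The orbits of $G$ on pairs make $X=G/K$ a finitely generated commutative scheme. The group acts on $\Omega$ by $gh=h\circ g^{-1}-h(g^{-1}o)$. This action preserves $\delta$, commutes with $W_1$, and satisfies $m_{gx}(ga,gb)=m_x(a,b)$. Extend each $p\in\Delta$ to $\Omega$ by $p(wh)=wp(h)$ for $w\in W_1$, and define
$$
(gp)(gh)=p(h)-h(g^{-1}o).
$$
This preserves (V1)--(V3) and the metric, and makes $\iota$ equivariant. An isometry is determined on a bounded set by its values at finitely many lattice points, so the action is continuous. The remaining statements follow from parts (a), (b) and (c) of the Main Theorem.
\end{proof}

\end{document}
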